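\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\jp}[1]{\langle #1\rangle}
\let\e=\varepsilon
\let\p=\partial
\let\O=\Omega

\begin{document}

\title[Convergence to equilibrium with specular reflection]{Convergence to equilibrium of the Boltzmann equation with specular reflection boundary for arbitrary large data}
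\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every renormalized solution of the hard-sphere Boltzmann equation in a bounded $C^2$ domain with specular reflection converges in $L^1$ to a single, possibly rotating, Maxwellian. The domain need not be convex, and only the bounds on mass, energy, entropy and entropy production are used. We also prove a nonlinear macroscopic estimate for these solutions. It is uniform in the Knudsen number and gives explicit time-averaged rates.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of large solutions to the Boltzmann equation
\begin{equation}\label{BE}
TF:=\p_tF+v\cdot\nabla_xF=\e^{-1}Q(F,F)\quad\text{for } (t,x,v)\in\R_+\times\O\times\R^3 .
\end{equation}
Here $\e>0$ is the Knudsen number, and $\O\subset\R^3$ is a bounded connected $C^2$ domain with outward normal $n$. The wall reflects specularly:
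\begin{equation}\label{BC}
F(t,x,v)=F(t,x,R_xv)\quad\text{for } x\in\p\O,\qquad R_xv=v-2(v\cdot n)n .
\end{equation}
With $\mathrm d\sigma$ the normalized measure on $\mathbb S^2$, the hard-sphere operator is
\[
Q=\iint|v-v_*|(F'F'_*-FF_*)\dd\sigma\dd v_*=Q_+-F\nu,\qquad \nu=\int|v-v_*|F_*\dd v_*,
\]
where $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. We write $z=(t,x)$ and $\jp v=(1+|v|^2)^{1/2}$, and we measure the entropy production by
\[
\cD(z,v)=\iint|v-v_*|(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\dd\sigma\dd v_*,\qquad D(z)=\int\cD(z,v)\dd v .
\]

\subsection{Renormalized solutions}
Since $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Qbound}
|Q|\le \cD+\sqrt{F\nu\cD}.
\end{equation}

\begin{definition}\label{def}
A \emph{solution with bound $A$} is a nonnegative $F\in C([0,\infty);L^1(\O\times\R^3))$ such that, for all $t$,
\begin{equation}\label{bounds}
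\iint F\ge\frac1A,\qquad \iint F(1+|v|^2+|\log F|)\le A,\qquad \frac1\e\int_0^\infty\!\!\int_\O D\le A,
\end{equation}
such that $T\log(1+F)=\e^{-1}Q/(1+F)$ in distributions, and whose traces satisfy \eqref{BC}.
\end{definition}

By \eqref{Qbound} and \eqref{bounds}, $Q/(1+F)$ is integrable for bounded $t$ and $v$. Hence $F$ is absolutely continuous, with derivative $\e^{-1}Q$, along almost every \emph{chord}, that is, every maximal piece of a free trajectory inside $\O$. The traces are the limits at the ends of the chords. Renormalized solutions were introduced by DiPerna and Lions \cite{DL,DL2}. For specular reflection in smooth domains they exist globally for all data with finite mass, energy and entropy; see \cite{Ham,M1} and the account in \cite{M2}. Our results apply to any solution, however it is constructed.

\subsection{Equilibria}
Let $\mathcal R_\O$ be the space of rigid fields $b(x)=\omega\times x+x_0$ tangent to $\p\O$. It is trivial unless $\O$ has an axis of symmetry. We set
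\[
\cS_0=\{a+b(x)\cdot v+c|v|^2:\ a,c\in\R,\ b\in\mathcal R_\O\},\qquad \cM=\{e^p:\ p\in\cS_0,\ c<0\}.
\]
The elements of $\cM$ are stationary solutions of \eqref{BE}--\eqref{BC}.

\subsection{Main results}
Our main result is that every solution has a limit.

\begin{theorem}\label{thm:main}
For every solution in the sense of Definition \ref{def} there is $M_\infty\in\cM$ such that
\[
\lim_{t\to\infty}\|F(t)-M_\infty\|_{L^1(\O\times\R^3)}=0 .
\]
\end{theorem}

Earlier results for large data are of two kinds. The compactness method of Arkeryd, Desvillettes and Lions \cite{Ark,Des,Lions} gives convergence to Maxwellians along subsequences of times. It gives no rate, and the limit may depend on the subsequence. For a diffuse isothermal wall this ambiguity disappears, because the wall fixes the temperature \cite{AN}. With a specular wall it remains: the bounds \eqref{bounds} allow energy to escape to large velocities and entropy to concentrate, so neither quantity determines the limit.

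Results of the second kind are conditional. Desvillettes and Villani \cite{DV}, following a program of Grad \cite{GradH}, obtain rates under uniform smoothness, decay and positivity assumptions; see also \cite{GMM}. On the torus these assumptions were recently reduced to one weighted $L^1_vL^\infty_x$ bound in \cite{HJKLP}, where unconditional convergence is listed as an open problem. Near equilibrium, the specular problem is treated in \cite{Guo,KL,DKL} for convex domains.

\begin{remark}
If $F$ conserves mass and the angular momenta $\iint F\,b\cdot v$, $b\in\mathcal R_\O$, then $M_\infty$ has the same values. Its energy is at most $\liminf_t\iint F|v|^2$. We do not prove that it equals the initial energy. This does follow from Theorem \ref{thm:main} if energy is conserved and $|v|^2F(t)$ is tight along one sequence $t\to\infty$.
\end{remark}

Our second result controls the distance to $\cM$ by the entropy production. For a time interval $I$ put
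\[
d_I=(1+\e^{-1})^2\int_I\int_\O D .
\]

\begin{theorem}\label{thm:macro}
There are a constant $C$ and a compact set $\cM_0\subset\cM$, depending only on $\O$ and $A$, with the following property. For every $\e>0$, every solution with bound $A$ and every interval $I$ with $1\le|I|\le50$, there is $M\in\cM_0$ such that
\begin{align}
\int_I\int_\O\min\{1,\|F-M\|_{L^1_v}\}\dd x\dd t&\le C\sqrt{d_I},\label{macro1}\\
\sup_{t\in I}\|F(t)-M\|_{L^1_{x,v}}&\le\frac C{\log(2+1/d_I)}.\label{macro2}
\end{align}
\end{theorem}

This is a large-data counterpart of the linear macroscopic estimates of Chen and Kim \cite{CK} and of Bernou, Carrapatoso, Mischler and Tristani \cite{BCMT}. Those rest on Korn's inequality \cite{DVKorn} and, in \cite{CK}, on the test function method of \cite{EGKM}. Our proof works with $\log F$ and needs no elliptic theory. The exponent in \eqref{macro1} cannot be improved, as small radial homogeneous perturbations of a Maxwellian show.

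\begin{coro}\label{coro}
Let $t_\e=\e+\e^{-1}$. For $t\ge1$, with $C=C(\O,A)$,
\begin{align*}
\frac1t\int_0^t\inf_{M\in\cM}\int_\O\min\{1,\|F-M\|_{L^1_v}\}\dd x\dd s&\le C\Big(\frac{t_\e}t\Big)^{1/2},\\
\frac1t\int_0^t\inf_{M\in\cM}\|F(s)-M\|_{L^1_{x,v}}\dd s&\le\frac C{\log(2+t/t_\e)} .
\end{align*}
\end{coro}

Thus arbitrary data relax on the viscous time scale $1/\e$ when $\e$ is small, and on the collision time scale $\e$ when $\e$ is large.

Theorem \ref{thm:macro} does not imply Theorem \ref{thm:main}. It lets the Maxwellian move by $\sqrt{d_I}$ in unit time, and these steps need not be summable. We show that the entropy relative to a hot Maxwellian $\Theta$, truncated where $F>\Theta$, increases by at most $Cd_I$. The obstacle is that small dense regions might exchange particles with the rest of the gas almost reversibly. Such a region is close to a local Maxwellian, so it emits dense particles in many directions. These particles produce entropy unless they are stopped by a much denser region. Iterating this alternative shows that few trajectories meet dense regions reversibly. Trajectories that graze the wall may bounce arbitrarily often, and we control them by comparison with transversal ones. The billiard flow is never used.

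Several ingredients come from elsewhere. Working with $\sqrt F$ and using dispersion to bound exceptional sets follows Golse and Saint-Raymond \cite{GSR}. Lemma \ref{lem:local} follows the compactness and linearization scheme of Bianchi and Egnell \cite{BE}, and uses the link between collision integrals and Strichartz norms that appears in \cite{Foschi}. Lemma \ref{lem:xray} is the $L^2$ argument of C\'ordoba and Mattila \cite{Cor,Mat}. The weight $\alpha$ below is a version of the kinetic distance of \cite{Guo}. Truncated entropies were used for the Landau equation in \cite{GGIV}.

\textbf{Outline}. Section \ref{sec:prelim} contains a local entropy production inequality and estimates on lines. Theorem \ref{thm:macro} is proved in Section \ref{sec:macro}. Dense regions are estimated in Section \ref{sec:dense}, and Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Implicit constants depend only on $\O$ and $A$, and in Section \ref{sec:main} also on $\Theta$.

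\section{Preliminary results}\label{sec:prelim}

We use four classical facts.
\begin{itemize}
\item[(F1)] A nonzero $F\ge0$ in $L^1(\R^3)$ with $FF_*=F'F'_*$ a.e. is a Maxwellian \cite{CIP}.
\item[(F2)] For the hard-sphere operator $\mathcal L$ linearized at a Maxwellian $m^2$, the gain part is compact on $L^2$. Moreover $\jp{\mathcal Lh,h}\ge c\int h^2\jp v$ whenever $h\perp m\,\mathrm{span}\{1,v,|v|^2\}$ \cite{Grad,CIP}. By scaling, $c$ is locally uniform in $m$.
\item[(F3)] If $U=\int e^{i(x\cdot v+t|v|^2)}h\dd v$, then $\|U\|_{L^{10/3}(\R^4)}\lesssim\|h\|_{L^2}$ \cite{Str}.
\item[(F4)] The coefficients of a quadratic polynomial $p$ satisfy $|p|\le C(K)\sup_S|p(v)|$ for every $S\subset B(0,K)$ with $|S|\ge1/K$ (Remez's inequality).
\end{itemize}

\subsection{The local Maxwellian}
The next lemma concerns functions of $v$ only. Its constants are absolute.

\begin{lemma}\label{lem:local}
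Let $F\ge0$ with $\int F\jp v<\infty$ and $D<\infty$. There is a function $\mu$, either zero or a Maxwellian $\mu=f\exp(-|v-u|^2/2\delta^2)$, such that
\begin{equation}\label{loc1}
\int(\sqrt F-\sqrt\mu)^2\nu\dd v\lesssim D .
\end{equation}
If $\mu\ne0$, then $F\ge f/10$ on nine tenths of the ball $B(u,\delta)$, and
\begin{equation}\label{loc2}
\nu(v)\approx f\delta^3(\delta+|v-u|).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\int F\nu$. If $\Lambda\lesssim D$ we take $\mu=0$. It therefore suffices to consider a sequence $F_n\neq0$ with $D_n/\Lambda_n\to0$, and to find Maxwellians for which the conclusions hold, with bounded constants, along a subsequence.

\emph{Step 1: tightness.} The statement is invariant under $F\mapsto aF(u+sv)$. Fix a small $\kappa>0$. We normalize so that $F_n$ has mass one, the unit ball carries mass at least $1-\kappa$, and no ball of radius $1/2$ does. Then $\Lambda_n\ge\kappa/2$.

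Let $m_n(s)=\int_{|v|>s}|v|F_n$. If $|v|>s\ge10$, $|v_*|\le1$ and $|\sigma\cdot v|\le|v|/10$, then $|v'|,|v'_*|>s/2$. Integrating $FF_*\le2F'F'_*+2(\sqrt{FF_*}-\sqrt{F'F'_*})^2$ over these collisions gives
\[
m_n(s)\lesssim D_n+m_n(s/2)\int_{|v|>s/2}F_n .
\]
For $s=10$ the last term is at most $\kappa(m_n(10)+10)$. Hence $m_n(10)\lesssim1+D_n$ if $\kappa$ is small. Since $\Lambda_n\le2\int|v|F_n$, it follows that $\int|v|F_n\lesssim1$, $\Lambda_n\approx1$ and $D_n\to0$. Consequently $\nu_n\approx\jp v$ and $m_n(s)\lesssim D_n+1/s$.

\emph{Step 2: compactness.} Put $g_n=\sqrt{F_n}$, and let $g$ be a weak $L^2$ limit. Let $\|\cdot\|$ be the norm of $L^2(|v-v_*|\dd v\dd v_*)$, and let $\Pi W=\int W(v',v'_*)\dd\sigma$. This is an orthogonal projection, and
\[
\|(1-\Pi)(g_n\otimes g_n)\|^2\lesssim D_n,\qquad\text{so that}\qquad\|\Pi(g_n\otimes g_n)\|^2\gtrsim1 .
\]
For $h\ge0$ and $U$ as in (F3), Plancherel's theorem gives
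\[
\|\Pi(h\otimes h)\|^2=c\|U\|_{L^4}^4\lesssim\|h\|_{L^2}^{10/3}\|h\|_{L^1}^{2/3}.
\]
If $g=0$, then $g_n\to0$ in $L^1_{\rm loc}$. The last bound with $h=g_n\one_{|v|\le s}$, together with Step 1, would then give a contradiction. So $g\ne0$.

Let $Eh=h\otimes e^{-|v|^2/4}$. The operator $E^*\Pi E$ is a multiple of the gain part in (F2), so $E^*\Pi$ is compact. Therefore
\[
E^*(g_n\otimes g_n)=g_n(v)\int|v-v_*|g_n(v_*)e^{-|v_*|^2/4}\dd v_*
\]
is precompact in $L^2_{\rm loc}$. The integral converges locally uniformly to a positive function. With Step 1 we get $g_n\to g$ in $L^2(\jp v\dd v)$. By (F1), $g^2$ is a Maxwellian.

\emph{Step 3: linearization.} Let $\gamma_n$ be a square root of a Maxwellian nearest to $g_n$ in $L^2$, and let $h_n=g_n-\gamma_n$. The parameters of $\gamma_n$ converge, $h_n\to0$ in $L^2(\jp v\dd v)$, and $h_n\perp\gamma_n\,\mathrm{span}\{1,v,|v|^2\}$. By (F2),
\[
\int h_n^2\jp v\lesssim\|(1-\Pi)(\gamma_n\otimes h_n+h_n\otimes\gamma_n)\|^2\lesssim D_n+\Big(\int h_n^2\jp v\Big)^2 .
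\]
For large $n$ the last term is absorbed, and $\mu=\gamma_n^2$ has the required properties.
\end{proof}

We apply the lemma at almost every $z$ and choose $\mu_z$, with parameters $(f,u,\delta)$, measurably. Put
\begin{equation}\label{edef}
e=\cD+(\sqrt F-\sqrt{\mu_z})^2\nu,\qquad\text{so that}\qquad\int e\dd v\lesssim D(z).
\end{equation}
Where $F>4\mu_z$ we have $F\nu\le4e$. Thus \eqref{Qbound} improves to
\begin{equation}\label{Qbound2}
|Q|\lesssim e+\sqrt{F\nu\cD}\,\one_{\mu_z\ge F/4}.
\end{equation}

\subsection{Lines and the boundary}
Write $\O=\{\xi>0\}$, where $\xi\in C^2(\R^3)$ satisfies $|\xi|,|\nabla\xi|,|\nabla^2\xi|\le1$ and $\nabla\xi\ne0$ on $\p\O$. For $x\in\O$ define
\[
\alpha(x,v)=\big(\xi+(v\cdot\nabla\xi)^2/\jp v^2\big)^{1/2}.
\]

\begin{lemma}\label{lem:geo}
\textup{(a)} $|\alpha(x,v)-\alpha(x,v')|\le2|v-v'|/\jp{v'}$.

\textup{(b)} If $W\subset\{\jp v\le V\}$ is a ball of radius $w$ and $r$ is small, then $|\{v\in W:\alpha(x,v)\le r\}|\lesssim rVw^2$.

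\textup{(c)} If $\alpha(x,v)\ge r$ and $\tau\le r/(30\jp v)$, then $\{|s|\le3\tau:x+sv\in\O\}$ is an interval. It contains $[0,\tau]$ or $[-\tau,0]$, and $\alpha\ge r/2$ on it.
\end{lemma}

\begin{proof}
Part (a) is elementary. In (b), $\alpha\le r$ forces $|\nabla\xi|\gtrsim1$ and $|v\cdot\nabla\xi|\le rV$. For (c) let $y=v\cdot\nabla\xi/\jp v$. Then $T\xi=\jp vy$ and $|Ty|\le\jp v$, so $|T\alpha|\le2\jp v$. Consider $|s|\le\alpha/(10\jp v)$. If $|y|\ge\alpha/2$ at $s=0$, then $\xi$ is monotone for these $s$. Otherwise $\xi\ge3\alpha^2/4$ at $s=0$, and $\xi$ stays positive.
\end{proof}

We denote lines by $\ell(t)=(t,x_0+tv)$, with measure $\mathrm d\ell=\mathrm dx_0\dd v$. For an interval $J$ and a function $\theta(z,v)$, extended by zero outside $\O$, we set
\[
X_J\theta(\ell)=\int_J\theta(\ell(t),v)\dd t .
\]
A \emph{grid of mesh $\tau$} is the family of intervals $[j\tau,(j+1)\tau]$. We often use that $s\mapsto\min\{1,s\}$ is subadditive.

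\begin{lemma}\label{lem:xray}
Let $S\subset\R^4$.

\textup{(a)} The lines that spend time at least $\tau/2$ in $S$ have measure $\lesssim|S|^2\tau^{-5}$.

\textup{(b)} $\int_{|v|\le1}(X_J\one_S)^2\dd\ell\lesssim|S|^{5/4}$.

\textup{(c)} Let $0\le\omega(z)\le K\eta$ on $J\times\R^3$. Suppose that $\omega$ has integral at most $K(ws)^3$ on every set $\{|t-t_0|\le s,\ |x-x_0-(t-t_0)u_0|\le ws\}$ with $s\le|J|$. Then
\[
\int_{|v-u_0|\le w}(X_J\omega)^2\dd\ell\lesssim Kw^3\log(2+\eta|J|)\int\omega\dd z .
\]
\end{lemma}

\begin{proof}
The change of variables $(\ell,t,t')\mapsto(z,z')=(\ell(t),\ell(t'))$ gives
\[
\mathrm d\ell\dd t\dd t'=|t-t'|^{-3}\dd z\dd z' .
\]
For (a), count the pairs of times in $S$ with $|t-t'|\ge\tau/8$. In (b) the kernel is $\lesssim|z-z'|^{-3}$, whose integral over $S$ is $\lesssim|S|^{1/4}$. In (c), fix $z$. The region $|t-t'|\le1/\eta$ contributes $\lesssim Kw^3$ by the pointwise bound. Each larger dyadic range of $|t-t'|$ contributes $\lesssim Kw^3$ by the integral bound.
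\end{proof}

\section{Macroscopic estimate and proof of Theorem \ref{thm:macro}}\label{sec:macro}

We translate time so that $I$ starts at $0$, and we let $d>0$ be any upper bound for $d_I$. It suffices to prove the estimates with $d$ in place of $d_I$, for small $d$. For $\bar F=\min\{F,K\}$ and $R\ge1$, \eqref{Qbound} gives
\begin{equation}\label{transport}
\int_I\int_\O\int_{|v|\le R}|T\bar F|\lesssim(KR^4d)^{1/2}+d .
\end{equation}

Call $z$ \emph{$K$-regular} if $\mu_z=e^{p_z}$ and the polynomial $p_z$ satisfies $|p_z|\le K$. At such a point $\nu\ge c(K)$, so
\begin{equation}\label{regular}
\int(\sqrt F-\sqrt{\mu_z})^2\dd v\le C(K)D(z).
\end{equation}

Two sets $X,Y\subset\O$ \emph{see each other} if every segment joining them lies in $\O$. For $z\in I\times Y$ and $z'\in I\times X$ we put $v=(x-x')/(t-t')$. On $\{|t-t'|\ge c\}$ this velocity is bounded, and it can replace $x$ or $x'$ as an integration variable. Hence, for fixed $K$,
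\begin{equation}\label{pairs}
\iint_{|t-t'|\ge c}|\bar F(z,v)-\bar F(z',v)|\dd z\dd z'\lesssim\sqrt d .
\end{equation}
We cover $\O$ by finitely many open sets $\O_j\subset\O$, each of which sees a ball $O_j\subset\O_j$. Since $\O$ is connected, every $\O_j$ can be reached from any other by finitely many steps $\O_i\cap\O_j\to O_j\to\O_j$ between sets that see each other.

\begin{lemma}\label{lem:regular}
There is $K=K(\O,A)$ such that all $z\in I\times\O$, outside a set of measure $\lesssim\sqrt d$, are $K$-regular. On a set $Z_0$ with $|Z_0|\gtrsim1$, the coefficient of $|v|^2$ in $p_z$ is at most $-1/K$.
\end{lemma}

\begin{proof}
We begin with a criterion. Suppose that $1/K\le F(z,\cdot)\le K$ on a subset of $B(0,K)$ of measure $1/K$, and that $D(z)$ is small. Then $\nu\ge c(K)$. By \eqref{loc1}, $1/(4K)\le\mu_z\le4K$ on half of that subset. By (F4), $z$ is $C(K)$-regular.

By \eqref{bounds}, for large $K$ the region $\{|v|\le K,\ 1/K\le F\le K\}$ carries mass at least $1/(2A)$ at each time. So the criterion applies on a set $Z_0$ with $|Z_0|\gtrsim1$, and we may assume $\int F\dd v\lesssim1$ there. Then $\int\mu_z\dd v\lesssim1$ on $Z_0$ by \eqref{regular}. This keeps the leading coefficient of $p_z$ away from zero.

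Next let $X$ and $Y$ see each other, and let $Z\subset I\times X$ be a set of $K$-regular points with $|Z|\gtrsim1$. Choose $c$ so that, for every $t$, at least half of $Z$ has $|t-t'|\ge c$. Truncate $F$ at a level four times larger than all relevant values $\mu_{z'}(v)$. By \eqref{regular} and \eqref{pairs},
\[
\int_{I\times Y}\Big(\int_{Z\cap\{|t-t'|\ge c\}}|\bar F(z,v)-\mu_{z'}(v)|\dd z'\Big)\dd z\lesssim\sqrt d .
\]
Outside a set of $z$ of measure $\lesssim\sqrt d$, both the inner integral and $D(z)$ are as small as we wish. For such $z$ we have $F(z,v)\approx1$ for a set of $z'$ of measure $\gtrsim1$, hence for a bounded set of $v$ of measure $\gtrsim1$. The criterion applies. Starting from $Z_0$, finitely many steps cover $\O$.
\end{proof}

We redefine $p_z=0$ on the exceptional set. By \eqref{regular} and \eqref{pairs}, for sets that see each other,
\begin{equation}\label{ppairs}
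\iint_{|t-t'|\ge c}|p_z(v)-p_{z'}(v)|\dd z\dd z'\lesssim\sqrt d .
\end{equation}

\begin{lemma}\label{lem:rigid}
There is $p^*\in\cS_0$ with $|p^*|\lesssim1$ and $\int_{I\times\O}|p_z-p^*_z|\dd z\lesssim\sqrt d$.
\end{lemma}

\begin{proof}
\emph{Step 1: the interior.} Let $\mathcal P$ be the space of functions $a+b\cdot v+c|v|^2$ whose coefficients are polynomials of degree at most two in $z$. Let $\cS=\{p\in\mathcal P:Tp=0\}$. Let $J,J'$ be the first and last thirds of $I$, and let $O=O_1$. For $z\in J\times O$ and $z'\in J'\times O$ put
\[
\Phi(z,z')=(t-t')^2p_z(v)=a(z)(t-t')^2+b(z)\cdot(x-x')(t-t')+c(z)|x-x'|^2 .
\]
This is a quadratic polynomial in $z'$, whose top order coefficients are $a(z),b(z),c(z)$. By \eqref{ppairs}, it is within $C\sqrt d$ in $L^1$ of $\Phi(z',z)$, which is a quadratic polynomial in $z$. The orthogonal projection onto quadratic polynomials in $z$ is bounded on $L^1(J\times O)$. Applying it, we find $q\in\mathcal P$ within $C\sqrt d$ of $p$ in $L^1(J\times O)$. In the same way we find $q'\in\mathcal P$ on $J'\times O$.

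The linear map $(q,q')\mapsto(t-t')^2(q_z(v)-q'_{z'}(v))$ acts on a finite-dimensional space, and its value at our pair is $O(\sqrt d)$. On its kernel, $q(t,x,v)=q'(t+s,x+sv,v)$ identically, so $q=q'\in\cS$. Thus some bounded $p^*\in\cS$ is within $C\sqrt d$ of $p$ in $L^1(J\times O)$.

Since $p^*$ is constant along lines, \eqref{ppairs} also holds for $p-p^*$. Suppose that $p-p^*$ is $O(\sqrt d)$ in $L^1(Z)$, where $Z$ is an interval times a ball, and that this ball sees $Y$. For $z\in I\times Y$, (F4) gives
\[
|p_z-p_z^*|\lesssim\int_{Z\cap\{|t-t'|\ge c\}}|(p_z-p_z^*)(v)|\dd z' .
\]
So the estimate passes to $I\times Y$, and after finitely many steps to $I\times\O$.

\emph{Step 2: the wall.} Let $w=|\bar F-e^{p^*}|\one_{|v|\le1}$, with a large fixed truncation level. Both $w$ and $Tw$ are $O(\sqrt d)$ in $L^1$. Integrating $T(\chi(t)\,w\,v\cdot\nabla\xi)$ for a fixed cutoff $\chi\ge0$ supported in $I$, we get
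\[
\int_I\int_{\p\O}\int\chi\,w\,(v\cdot n)^2\lesssim\sqrt d .
\]
Now $\bar F$ satisfies \eqref{BC}, whereas $p^*(v)-p^*(R_xv)=2(b^*\cdot n)(v\cdot n)$. Hence $\int_I\int_{\p\O}\chi|b^*\cdot n|\lesssim\sqrt d$. As $\cS$ is finite-dimensional, we may change $p^*$ by $O(\sqrt d)$ so that $b^*\cdot n=0$ on $\R\times\p\O$.

It remains to see that $p^*\in\cS_0$, which is classical \cite{Des}. The equation $Tp^*=0$ reads
\[
\nabla c^*=0,\qquad\p_tc^*\,\mathrm{Id}+\nabla^{\rm sym}b^*=0,\qquad\p_tb^*+\nabla a^*=0,\qquad\p_ta^*=0 .
\]
Since $\int_\O\operatorname{div}b^*=0$, the function $c^*$ is constant and $b^*(t)\in\mathcal R_\O$. Then $\p_tb^*$ is rigid and a gradient, so it is a constant vector. Being tangent to $\p\O$, it vanishes. Thus $a^*$ is constant as well.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:macro}}]
Comparing $p^*$ with $p$ on $Z_0$ gives $c^*\le-1/(2K)$. So $M=e^{p^*}$ lies in a fixed compact set $\cM_0\subset\cM$. At regular points where $|p_z-p_z^*|$ is small, \eqref{regular} gives
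\[
\|F-M\|_{L^1_v}\lesssim|p_z-p^*_z|+\sqrt{D(z)}+D(z).
\]
The other points have measure $\lesssim\sqrt d$. This proves \eqref{macro1}.

Now take $K=R=d^{-1/10}$. The function $|\bar F-M|\one_{|v|\le R}$ satisfies \eqref{BC}, so its integral over $\O\times\R^3$ varies in time by at most the quantity \eqref{transport}. By \eqref{macro1}, the time average of this integral is $\lesssim KR^3\sqrt d$. The integral is therefore $\lesssim d^{1/10}$ for all $t\in I$. By \eqref{bounds}, the regions $\{F>K\}$ and $\{|v|>R\}$ carry mass $\lesssim1/\log K+R^{-2}$. This proves \eqref{macro2}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{coro}}]
We have $\sum_kd_{[k,k+1]}\le2At_\e$. The first bound follows from \eqref{macro1} and the Cauchy--Schwarz inequality. For the second, at most $2At(t_\e/t)^{1/2}$ indices $k$ have $d_{[k,k+1]}>(t_\e/t)^{1/2}$. We apply \eqref{macro2} to the others.
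\end{proof}

\section{Estimate of the dense regions}\label{sec:dense}

From now on $\e=1$. This loses nothing in Theorem \ref{thm:main}, since we may replace $F$ by $F/\e$.

\subsection{The bad set}
Let $\cK$ be the set of $e^p$ with $|p-\log M(x,\cdot)|\le\eta_0$ for some $M\in\cM_0$ and $x\in\bar\O$. For small $\eta_0$ it is a compact set of Maxwellians. Fix $\Theta_0=Ce^{-c|v|^2}$ with $\Theta_0\ge4\mu$ for all $\mu\in\cK$. With $\bar\nu(z)=\int F\jp v\dd v$, define
\[
\cB=\{z:\ \mu_z\notin\cK\ \text{ and }\ 1+\bar\nu(z)>C_1D(z)\}.
\]
Let $B_1$ be the unit ball of velocities. By Lemma \ref{lem:geo}(b), we can fix $c_1>0$ so that $\alpha(x,\cdot)\ge c_1$ on seven eighths of $B_1$, for every $x$.

\begin{lemma}\label{lem:bad}
For suitable $C_1$ and $0<\eta\le\frac12\inf\{M(x,v):M\in\cM_0,\ x\in\O,\ |v|\le1\}$ the following hold.

\textup{(a)} For every $z$, $\nu\gtrsim\bar\nu$ on seven eighths of $B_1$.

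\textup{(b)} If $z\notin\cB$, then $\int F\one_{F>\Theta_0}\jp v\dd v\lesssim D(z)$ and $\nu\lesssim\jp v(1+D(z))$.

\textup{(c)} If $z\in\cB$ and $M\in\cM_0$, then $|F-M|>\eta$ on three quarters of $B_1$.
\end{lemma}

\begin{proof}
(a) Let $\rho=\int F\dd v$. For $v,v'\in B_1$ we have $\bar\nu\le2\rho+\nu(v)$ and $\rho|v-v'|\le\nu(v)+\nu(v')$. So for small $c$ the set $\{v\in B_1:\nu\le c\bar\nu\}$ has diameter at most $8c$.

(b) If $\mu_z\in\cK$, use \eqref{loc1} and \eqref{loc2}. Otherwise $\bar\nu\le C_1D$.

(c) Suppose that $|F-M|\le\eta$ on a quarter of $B_1$. Then $\nu\gtrsim1$ everywhere, and by (a), $\nu\gtrsim1+\bar\nu>C_1D$ on half of this set. If $C_1$ is large in terms of $\eta$, then \eqref{loc1} gives $|\mu_z-M|\le2\eta$ on a set of measure $|B_1|/16$. For small $\eta$, (F4) gives $\mu_z\in\cK$, a contradiction.
\end{proof}

\subsection{Classes and contact sets}
Fix a bounded time interval $I_0\subset[1,\infty)$ of length at most $50$, and let $I_1=I_0+[-1,1]$. Put
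\[
\fb=|\cB\cap(I_1\times\O)|,\qquad\text{and let}\qquad\int_{I_1}\int_\O D\le d\le1 .
\]
A \emph{class} is a pair $(L,V)$ of integer powers of two such that
\[
V\ge1,\qquad P:=LV^3\ge P_0,\qquad LV^2\ge P^{1/50}.
\]
Here $P_0$ is a large constant. One should think of $L$ as a value of $F$, of $V$ as a speed, and of $P$ as a density. Note that $V\le P$, so each value of $P$ belongs to $O(\log P)$ classes. To a class we attach
\[
r=P^{-1/10},\qquad\tau=\frac r{30V},\qquad I_P=\{t:\operatorname{dist}(t,I_0)\le1-P^{-1/20}\}.
\]
For $J$ in the grid of mesh $\tau$, let $E_J$ be the set of lines with $V/30\le\jp v\le V$ that lie in $\O$ and have $F\ge L$ and $\alpha\ge r$ for a set of times $t\in J\cap I_P$ of positive measure. We define
\[
N(L,V)=V^{-3}\sum_J|E_J| .
\]

If $\mu_z\ne0$, let $L_z$ be the largest power of two with $L_z\le f/10$. Let $V_z$ be the smallest power of two with $V_z\ge\jp u+\delta$, and let $P_z=L_zV_z^3$. Then $\jp v\le V_z$ on $B(u,\delta)$, and $\jp v\ge V_z/30$ on all but $1/125$ of this ball.

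The \emph{contact set} $\cC(L,V)$ of a class consists of the $(z,v)$ with $t\in I_P$, $(L_z,V_z)=(L,V)$ and
\[
|v-u|\le\delta\log^3P,\qquad\alpha(x,v)\ge r\log^4P,\qquad\nu(z,v)\ge1 .
\]
For $V'\ge1$, summing over the grid of the class, we put
\[
\fc(L,V;V')=\sum_J\int_{\jp v\le V'}\min\{1,X_J(\nu\one_{\cC(L,V)})\}\dd\ell .
\]
The next lemma says that dense regions emit about as many lines as they absorb.

\begin{lemma}\label{lem:contact}
For every class, $\fc(L,V;V')\lesssim V'^3(\log P)^{20}N(L,V)$.
\end{lemma}

\begin{proof}
On the contact set, \eqref{loc2} gives $1\le\nu\lesssim L\delta^4\log^3P\lesssim P^3$. Hence $1/P\le\delta\le P$, and $\delta$ lies in one of $O(\log P)$ ranges $[\delta_0,2\delta_0)$. Fix one range and put $w=\delta_0\log^3P$. Restrict further to $t\in J$, to $\jp v\le V'$, and to $u$ in one cube of a lattice of side $w$. Call the resulting piece $\cC'$, and assume that it is not empty. Then $V\lesssim V'+w$. Let $W$ be the ball of radius $Cw$ about the center $u_0$ of the cube. The velocities of $\cC'$ lie in $U=W\cap\{\jp v\le V'\}$, and
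\begin{equation}\label{Usize}
|U|/w^3\lesssim\min\{1,V'/w\}^3\lesssim(V'/V)^3 .
\end{equation}

Define
\[
\theta=\frac{\nu\one_{\cC'}}{\max\{1,X_J(\nu\one_{\cC'})\}},\qquad\omega(z)=\int\theta\dd v .
\]
Then $\int\omega$ is the contribution of $\cC'$, and $\omega\lesssim|U|P^3$. Each line has $X_J\theta\le1$. The lines with $v\in U$ that meet one of the sets in Lemma \ref{lem:xray}(c) have measure $\lesssim|U|(ws)^3$. Therefore
\begin{equation}\label{L2}
\int_{v\in W}(X_J\omega)^2\dd\ell\lesssim|U|w^3\log P\int\omega .
\end{equation}

Let $\omega(z)>0$. We claim that $\alpha(x,\cdot)\ge r$ on nine tenths of $B(u,\delta)$. If $\delta/V\ge r\sqrt{\log P}$, this follows from Lemma \ref{lem:geo}(b). Otherwise take $v$ with $(z,v)\in\cC'$. For $v'\in B(u,\delta)$ with $\jp{v'}\ge V/30$, Lemma \ref{lem:geo}(a) gives
\[
\alpha(x,v')\ge r\log^4P-Cr(\log P)^{7/2}\ge r .
\]
This proves the claim. With Lemma \ref{lem:local}, it shows that for at least half of the $v'\in B(u,\delta)$ the point $(z,v')$ satisfies the conditions defining $E_J$. Let $E_J^W$ be the part of $E_J$ with velocity in $W$. Then
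\[
\delta_0^3\int\omega\lesssim\int_{E_J^W}X_J\omega\dd\ell\lesssim|E_J^W|^{1/2}\Big(|U|w^3\log P\int\omega\Big)^{1/2}
\]
by \eqref{L2}. With \eqref{Usize} we obtain $\int\omega\lesssim(V'/V)^3(\log P)^{19}|E_J^W|$. The balls $W$ have bounded overlap. We sum over cubes, over $J$ and over $\delta_0$.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop:iter}
If $P_0$ is large, every class satisfies $N(L,V)\lesssim(d+\fb^{4/5})P^{-1/100}$. Consequently, for $P_*\ge P_0$,
\begin{equation}\label{contactsum}
\sum_{\text{classes with }P\ge P_*}\fc(L,V;V')\lesssim V'^3(d+\fb^{4/5})P_*^{-1/200}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\ell\in E_J$. By Lemma \ref{lem:geo}(c), $\ell$ contains a segment $\Sigma$ in $\O$ of duration $\tau$, with $F\ge L$ at one end and $\alpha\ge r/2$ throughout. Its times lie in $3J$, and in $I_{P'}$ for every $P'\ge P^{31/30}$. The intervals $3J$ have bounded overlap. We distinguish three cases and estimate their contributions to $N(L,V)$.

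\emph{Case 1: $F\ge L/2$ on $\Sigma$.} Since $LV^2\ge P_0^{1/50}$, we have $L/2>\Theta_0(v)$. By Lemma \ref{lem:bad}(b), the lines with half of $\Sigma$ outside $\cB$ contribute
\[
\lesssim\frac d{\tau LV^4}\lesssim dP^{-9/10}.
\]
For the other lines we have two bounds. Lemma \ref{lem:xray}(a) gives $\fb^2\tau^{-5}V^{-3}\approx\fb^2V^2r^{-5}$. The energy bound gives $(\tau LV^5)^{-1}\approx(rPV)^{-1}$. Their geometric mean with weights $2/5$ and $3/5$ is
\[
\fb^{4/5}V^{1/5}P^{-3/5}r^{-13/5}\le\fb^{4/5}P^{-7/50}.
\]

In the remaining cases $F$ passes from $L$ to $L/2$, so that
\begin{equation}\label{drop}
\int_\Sigma|Q|\one_{L/2\le F\le L}\dd t\ge L/2 .
\end{equation}
Let $G$ be the set where $\mu_z(v)\ge L/8$ and $\nu>P^{21/20}V$.

\emph{Case 2: \eqref{drop} holds and $\int_\Sigma\nu\one_G\le1$.} Then $\int_\Sigma\nu\one_{\mu_z\ge L/8}\lesssim P^{19/20}$. By \eqref{Qbound2},
\[
L\lesssim\int_\Sigma e+\Big(LP^{19/20}\int_\Sigma e\Big)^{1/2},\qquad\text{so}\qquad\int_\Sigma e\gtrsim LP^{-19/20}.
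\]
By \eqref{edef}, these lines contribute $\lesssim dP^{-1/20}$.

\emph{Case 3: \eqref{drop} holds and $\int_\Sigma\nu\one_G>1$.} Consider a point of $\Sigma\cap G$, and put
\[
s=1+\log(8f/L),\qquad a=P_z/P,\qquad q=V_z/V .
\]
From $\mu_z(v)\ge L/8$ we get $s\ge1$ and $|v-u|\lesssim\delta\sqrt s$. Hence $q\gtrsim s^{-1/2}$ and $\nu\lesssim P_zV_z\sqrt s$. Since $a\approx(f/L)q^3$, it follows that $s\lesssim\log(2+a)$ and $q^3\lesssim a$. The lower bound on $\nu$ gives
\[
P^{1/20}\lesssim aq\sqrt s\lesssim a^{4/3}\sqrt{\log(2+a)} .
\]
For large $P_0$ this implies $a\ge P^{1/30}$, that is, $P_z\ge P^{31/30}$. Also
\[
L_zV_z^2=(a/q)LV^2\gtrsim a^{2/3}\ge P_z^{2/93}.
\]
As $2/93>1/50$, the pair $(L_z,V_z)$ is a class. Its mesh is at most $\tau$, because $a^{-1/10}/q\le1$. Finally $s\lesssim\log P_z$ and $\alpha\ge r/2\ge\frac12P_z^{-3/31}$. So the point lies in $\cC(L_z,V_z)$. By subadditivity, the lines of Case 3 contribute at most $CV^{-3}\sum\fc(L',V';V)$, where the sum is over the classes with $P'\ge P^{31/30}$.

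Using Lemma \ref{lem:contact}, we conclude that
\begin{equation}\label{recursion}
N(L,V)\lesssim(d+\fb^{4/5})P^{-1/20}+\sum_{P'\ge P^{31/30}}(\log P')^{20}N(L',V'),
\end{equation}
with a constant independent of $P_0$.

We claim that $S=\sup P^{1/100}N(L,V)$ is finite. In Case 1 the energy bound alone gives $(rPV)^{-1}\le P^{-9/10}$. By \eqref{transport}, the lines satisfying \eqref{drop} contribute
\[
\lesssim\frac{(LV^4)^{1/2}+1}{LV^3}=(LV^2)^{-1/2}+P^{-1}\lesssim P^{-1/100}.
\]
This proves the claim. Now \eqref{recursion} gives
\[
S\lesssim d+\fb^{4/5}+S\,P_0^{-1/3000}(\log P_0)^{21},
\]
and the last term is absorbed for large $P_0$. Lemma \ref{lem:contact} then gives \eqref{contactsum}.
\end{proof}

\subsection{The size of the bad set}
Let $\tau_0=c_1/60$. Summing over the grid of mesh $\tau_0$, we define
\[
\fa(I_0)=\sum_J\int_{|v|\le1}\min\{1,X_{J\cap I_0}(\nu\one_\cB\one_{\alpha\ge c_1})\}\dd\ell .
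\]

\begin{proposition}\label{prop:bad}
Let $k\ge20$ and $I^*=[k-20,k+21]$. If $d\ge d_{I^*}$ is small, then
\[
|\cB\cap([k-1,k+2]\times\O)|\lesssim d^{4/3},\qquad\fa([k,k+1])\lesssim d .
\]
\end{proposition}

\begin{proof}
Let $M$ be given by Theorem \ref{thm:macro} on $I^*$, and let $I_0$ be any interval with $I_1\subset I^*$. Let $E'_J$ be the set of lines with $|v|\le1$ on which $\alpha\ge c_1$ and $|F-M|>\eta$ for a set of times in $J\cap I_0$ of positive measure. We claim that
\begin{equation}\label{slow}
\sum_J|E'_J|+\fa(I_0)\lesssim d+\fb^{4/5}.
\end{equation}

Consider a point with $|v|\le1$, $\alpha\ge c_1/2$, $\operatorname{dist}(t,I_0)\le1/2$ and $\mu_z(v)\gtrsim1$. Then $f\gtrsim1$, so $L_zV_z^2\gtrsim P_z^{2/3}$, $|v-u|\lesssim\delta\sqrt{\log(2+P_z)}$ and $\nu\lesssim P_z^2$. Hence there is a constant $\nu_0$ such that, if $\nu>\nu_0$, the point lies in the union $\cC$ of all contact sets. All meshes are below $\tau_0$ if $P_0$ is large, so \eqref{contactsum} gives
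\begin{equation}\label{slowcontact}
\sum_J\int_{|v|\le1}\min\{1,X_{3J}(\nu\one_\cC)\}\dd\ell\lesssim d+\fb^{4/5}.
\end{equation}

A line of $E'_J$ contains a segment $\Sigma$ in $\O$ of duration $\tau_0$, with $|F-M|>\eta$ at one end and $\alpha\ge c_1/2$ throughout. Note that $M$ is constant along $\Sigma$.

Suppose first that $|F-M|\ge\eta/2$ on $\Sigma$. Let $S$ be the set of $z\in I^*\times\O$ where $\|F-M\|_{L^1_v}$ or $D(z)$ exceeds a small constant. By \eqref{macro1}, $|S|\lesssim\sqrt d$. Outside $S$ we have $\nu\gtrsim1$, and by \eqref{loc1} the Maxwellian $\mu_z$ is so close to $M$ that $|\mu_z-M|\le\eta/4$ on $B_1$. So $e\gtrsim1$ on $\Sigma\setminus S$. The lines with half of $\Sigma$ outside $S$ have total measure $\lesssim d$. By Lemma \ref{lem:xray}(a), the others have measure $\lesssim|S|^2\lesssim d$.

Otherwise $\int_\Sigma|Q|\one_{|F-M|\le\eta}\ge\eta/2$, and $F\approx1$ on the set of integration. By \eqref{Qbound2}, either $\int_\Sigma e\gtrsim1$ or $\int_\Sigma\nu\one_\cC>1$. With \eqref{slowcontact}, this bounds $\sum_J|E'_J|$.

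On a line outside $E'_J$ we have $F\approx1$ at almost every time of $J\cap I_0$ with $\alpha\ge c_1$. At these times
\[
\nu\one_\cB\lesssim e+\nu_0\one_\cB+\nu\one_\cC .
\]
This completes the proof of \eqref{slow}.

Let $\cB_J$ be the part of $\cB$ with $t\in J\cap I_0$. By Lemma \ref{lem:bad}(c), at each $z\in\cB_J$ half of $B_1$ satisfies both $\alpha\ge c_1$ and $|F-M|>\eta$. Lemma \ref{lem:xray}(b) gives
\[
|\cB_J|\lesssim\int_{E'_J}X_J\one_{\cB_J}\dd\ell\lesssim|E'_J|^{1/2}|\cB_J|^{5/8}.
\]
So $|\cB_J|\lesssim|E'_J|^{4/3}$, and
\begin{equation}\label{boot}
|\cB\cap(I_0\times\O)|\lesssim(d+\fb^{4/5})^{4/3}.
\end{equation}
By \eqref{macro1} and Lemma \ref{lem:bad}(c), $|\cB\cap(I^*\times\O)|\lesssim d^{1/2}$. Each use of \eqref{boot} shortens the interval by one at each end and multiplies the exponent of $d$ by $16/15$, until it reaches $4/3$. Sixteen steps suffice. The bound on $\fa$ then follows from \eqref{slow}.
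\end{proof}

\section{Truncated entropy and proof of Theorem \ref{thm:main}}\label{sec:main}

Fix $\Theta\in\cM$ with $\Theta\ge\Theta_0$, and let $K=\sup\Theta$. Let $\beta(s)=s\log s-s$ for $s\le1$, and $\beta(s)=-1$ for $s\ge1$. We define
\[
H_\Theta(t)=\iint\Theta\,\beta(F/\Theta)\dd x\dd v,\qquad\psi=\min\{\log(F/\Theta),0\}.
\]

\begin{proposition}\label{prop:mono}
If $k\ge20$ and $d\ge d_{[k-20,k+21]}$ is positive and small, then
\[
H_\Theta(k+1)-H_\Theta(k)\lesssim d .
\]
\end{proposition}

We take $I_0=[k,k+1]$, so that $\fb\lesssim d^{4/3}$ and $d+\fb^{4/5}\lesssim d$. Put $\lambda=\log(1/d)$ and $\gamma=1/25$. The \emph{resonant set} $\Gamma$ consists of the $(z,v)$ with $t\in I_0$, $z\in\cB$, $\mu_z\ne0$ and
\[
|v|\le\lambda,\qquad L_zV_z^2\ge d^{-2\gamma},\qquad|v-u|\le\delta\log^3P_z .
\]
Chords are now restricted to $t\in I_0$. An integral over chords means a sum over the chords of each line, integrated in $\mathrm d\ell$.

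\subsection{Resonant collisions}

\begin{lemma}\label{lem:res}
$\displaystyle\int_{\rm chords}\min\Big\{1,\int\nu\one_\Gamma\dd t\Big\}\lesssim d$.
\end{lemma}

\begin{proof}
We split $\Gamma$ and use subadditivity. The part where $\nu\le1$ contributes $\lesssim\lambda^3\fb$. Where $V_z\ge d^{-2}$, Lemma \ref{lem:local} gives $\nu\lesssim f\delta^3V_z\lesssim V_z^{-1}\int F\jp v^2\dd v$, so this part contributes $\lesssim\lambda^3d^2$. On the rest of $\Gamma$ we have $P_z\le(L_zV_z^2)^{26}$. So $(L_z,V_z)$ is a class with $P_z\ge d^{-2\gamma}$, and $\nu\lesssim P_z^3$.

\emph{Non-grazing part: $\alpha\ge P_z^{-1/10}\log^4P_z$.} These points lie in contact sets. On $\cC(L,V)$ we have $\jp v\lesssim V\log^3P$. By Lemma \ref{lem:geo}(c), the points of $\cC(L,V)$ on a given line, in a given interval of the grid of the class, belong to a single chord. Hence \eqref{contactsum} bounds this part by $C\lambda^3d^{1+\gamma/100}$.

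\emph{Grazing part.} Here $\alpha\le P_z^{-1/11}$. For dyadic $r$, let $\Gamma_r$ be the subset where $r\le\alpha<2r$. On it $\nu\lesssim r^{-33}$. It is empty unless $r\le d^{2\gamma/11}$, so we may assume that $\lambda\lesssim\log(1/r)$. Put
\[
\theta=\frac{\nu\one_{\Gamma_r}}{\max\{1,\int_{\rm chord}\nu\one_{\Gamma_r}\dd t\}},\qquad\omega=\int\theta\dd v .
\]
We must estimate $\int\omega$. The function $\omega$ is supported in the layer $\{\xi\le4r^2\}$. Over any spatial ball of radius $r$, the velocities of $\Gamma_r$ lie in one slab of $B(0,\lambda)$ of thickness $O(r\lambda)$, which has volume $\lesssim r\lambda^3$. In particular
\begin{equation}\label{omegabd}
\omega\lesssim r\lambda^3r^{-33},\qquad\omega\lesssim r\lambda^4\,\bar\nu\one_\cB .
\end{equation}

We claim that $\omega$ has integral $\lesssim r\lambda^7s^3$ on every set $\{|t-t_0|\le s,\ |x-x_0|\le s\}$ with $s\le\tau_0$. Let $s\le r$. The lines with velocity in the slab that meet this set have measure $\lesssim r\lambda^3(\lambda s)^3$. By Lemma \ref{lem:geo}(c), a chord that meets $\Gamma_r$ lasts a time $\gtrsim r/\lambda$ before it is restricted to $I_0$. So each line has $O(\lambda)$ such chords in the set, and $\theta$ has integral at most one on each. This proves the claim for $s\le r$. For $s>r$, the part of the layer in the set is covered by $O((s/r)^3)$ sets of size $r$.

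Let $J$ belong to the grid of mesh $\tau_0$, and put $\kappa=r\lambda^7\log(1/r)$. Lemma \ref{lem:xray}(c) gives
\begin{equation}\label{grazL2}
\int_{|v|\le1}(X_J\omega)^2\dd\ell\lesssim\kappa\int_{J\times\O}\omega .
\end{equation}
Let $\chi(z,v)$ be the indicator of the set where $|v|\le1$, $\alpha\ge c_1$ and $\nu\ge c\bar\nu$. By Lemma \ref{lem:bad}(a), $\int\chi\dd v\gtrsim1$ for every $z$. By \eqref{omegabd},
\[
X_J(\omega\chi)\lesssim\kappa Y,\qquad Y:=X_{J\cap I_0}(\nu\one_\cB\one_{\alpha\ge c_1}).
\]
Let $C_2$ be large. If $X_J\omega\le C_2\kappa$, then $X_J(\omega\chi)\le C_2\kappa\min\{1,Y\}$. Otherwise $X_J(\omega\chi)\le(X_J\omega)^2/(C_2\kappa)$. Integrating over lines and using \eqref{grazL2}, we get
\[
\int_{J\times\O}\omega\lesssim C_2\kappa\int_{|v|\le1}\min\{1,Y\}\dd\ell+\frac1{C_2}\int_{J\times\O}\omega .
\]
We absorb the last term and sum over $J$. By Proposition \ref{prop:bad},
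\[
\int\omega\lesssim\kappa\,\fa(I_0)\lesssim r\log^8(1/r)\,d .
\]
This is summable over dyadic $r$.
\end{proof}

\subsection{Non-resonant collisions}

\begin{lemma}\label{lem:nonres}
For $z\in\cB$ with $t\in I_0$, let $\cT=\{|v|\le\lambda:\ d^2\le F\le K,\ (z,v)\notin\Gamma\}$. Then
\[
\lambda\int_\cT F\nu\dd v\lesssim D(z)+d^{-7\gamma}.
\]
\end{lemma}

\begin{proof}
We write $\mu=\mu_z$ and $D=D(z)$. First,
\begin{equation}\label{maxpart}
\int_\cT\mu\nu\dd v\lesssim\lambda^4d^{-4\gamma}.
\end{equation}
Indeed, if $\mu\ne0$ and $L_zV_z^2<d^{-2\gamma}$, then $\mu\nu\lesssim\lambda(L_zV_z^2)^2$ by \eqref{loc2}. If $L_zV_z^2\ge d^{-2\gamma}$, then $y=|v-u|/\delta>\log^3P_z$ on $\cT$, and $\mu\nu\lesssim P_z^2(1+y)e^{-y^2/2}\lesssim1$. Let $\cN=\{F>4\mu\}$. By \eqref{loc1} and \eqref{maxpart},
\begin{equation}\label{rates}
\int_\cN F\nu\lesssim D,\qquad\int_\cT F\nu\lesssim D+\lambda^4d^{-4\gamma}.
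\end{equation}
It remains to gain a factor $\lambda$ in front of $D$.

Denote the collision partner by $w$ and the outgoing velocities by $v',w'$. We estimate the measure $|v-w|F(v)F(w)\dd\sigma\dd w\dd v$ of five sets of collisions with $v\in\cT$. Each set is taken outside the previous ones, and together they cover all such collisions.

(i) \emph{$F(v')F(w')\le d^\gamma F(v)F(w)$.} The logarithm in $\cD$ has size at least $\gamma\lambda$, so the measure is $\lesssim D/\lambda$.

(ii) \emph{$\min\{|v'-w|,|w'-w|\}\le|v-w|/\lambda$.} These $\sigma$ have measure $\lesssim\lambda^{-2}$. By \eqref{rates}, we get $\lambda^{-2}D+\lambda^2d^{-4\gamma}$.

(iii) \emph{$|w|\le d^{-\gamma}$ and $F(w)\le80d^{-2\gamma}$.} The measure is $\lesssim\lambda^3d^{-6\gamma}$.

(iv) \emph{$|w|>d^{-\gamma}$.} We use $F(v)F(w)\le d^{-\gamma}F(v')F(w')$. If $v',w'\notin\cN$, then $F(v')F(w')\le16\mu(v)\mu(w)$. By \eqref{loc2} and \eqref{maxpart}, this part is $\lesssim\lambda^4d^{-5\gamma}$. If $v'$ or $w'$ lies in $\cN$, we exchange incoming and outgoing velocities. For fixed $(v',w')$ the collision sphere has diameter $\gtrsim d^{-\gamma}$, so only a fraction $O(\lambda^2d^{2\gamma})$ of it has $|v|\le\lambda$. By \eqref{rates}, this part is $\lesssim\lambda^2d^\gamma D$.

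(v) \emph{$F(w)>80d^{-2\gamma}$.} By symmetry in $\sigma$ we may assume $F(v')\ge F(w')$. Then $F(v')^2\ge d^\gamma F(v)F(w)\gtrsim d^{-\gamma}F(v)^2$, so
\[
F(v)\lesssim d^{\gamma/2}F(v').
\]
We claim that $w\in\cN$ or $v'\in\cN$. If not, then $\mu(w)\ge20d^{-2\gamma}$ and $\mu(v')\ge d^2$. The first bound gives $L_z\ge d^{-2\gamma}$, so $\lambda\lesssim\log P_z$. Both $w$ and $v'$ are then within $C\delta\sqrt{\log P_z}$ of $u$. Since $|v-w|\le\lambda|v'-w|$, we get $|v-u|\lesssim\delta(\log P_z)^{3/2}$. Thus $(z,v)\in\Gamma$, a contradiction.

For fixed $w$ we use Carleman's change of variables
\[
|v-w|\dd\sigma\dd v=c\,|v'-w|^{-1}\dd S(w')\dd v',
\]
where $w'$ ranges over the plane through $w$ orthogonal to $v'-w$. Here $|w'-w|\le\lambda|v'-w|$. So the measure of (v) is at most
\[
C\lambda^2d^{\gamma/2}\iint|v'-w|F(v')F(w)\big(\one_\cN(v')+\one_\cN(w)\big)\dd v'\dd w\lesssim\lambda^2d^{\gamma/2}D .
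\]
Adding the five bounds and multiplying by $\lambda$ proves the lemma.
\end{proof}

\subsection{Proposition \ref{prop:mono} and Theorem \ref{thm:main}}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:mono}}]
\emph{Step 1: the entropy identity.} We have $F|\psi|\le\Theta$. If $F<\Theta$, put $a=F'F'_*$ and $b=FF_*\le\Theta F_*$. Then
\[
a|\psi|=a\log\frac ab+a\log\frac{\Theta F_*}a\lesssim(a-b)\log\frac ab+\Theta F_* .
\]
Hence
\begin{equation}\label{psiQ}
|\psi|(Q_++F\nu)\lesssim\cD+\Theta\nu,\qquad\psi Q\le|\psi|F\nu\le\Theta\nu .
\end{equation}
In particular $\psi Q$ is integrable. Approximating $\beta$ by Lipschitz functions, we find that $h=\Theta\beta(F/\Theta)$ has derivative $\psi Q$ along almost every chord. Moreover $|h|\le\Theta$, and $h$ satisfies \eqref{BC}. The boundary terms therefore cancel, and
\[
H_\Theta(k+1)-H_\Theta(k)=\int_{I_0}\int_\O\int\psi Q .
\]

\emph{Step 2: outside $\cB$.} By \eqref{psiQ} we may symmetrize:
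\[
\int\psi Q\dd v=\frac12\iiint|v-v_*|(FF_*-F'F'_*)_+(\psi'+\psi'_*-\psi-\psi_*)\dd\sigma\dd v_*\dd v .
\]
If $F\le\Theta$ and $F_*\le\Theta_*$, the integrand is nonpositive, because $\log\Theta$ is a collision invariant. If $F>\Theta$, then $\psi=0$, and the integrand is at most $|v-v_*|FF_*|\psi_*|\le|v-v_*|F\Theta_*$. The case $F_*>\Theta_*$ is symmetric. By Lemma \ref{lem:bad}(b), for $z\notin\cB$,
\[
\int\psi Q\dd v\lesssim\int F\one_{F>\Theta}\jp v\dd v\lesssim D(z).
\]

\emph{Step 3: inside $\cB$.} By \eqref{psiQ}, the velocities $|v|>\lambda$ contribute $\lesssim e^{-c\lambda^2}\lesssim d$. For $|v|\le\lambda$ we integrate chord by chord.

On a chord with $\int\nu\one_\Gamma\le1$ we use
\[
\one_\cB\,\psi Q\lesssim\nu\one_\Gamma+\lambda F\nu\one_\cB\one_\cT+d^{3/2}\nu,
\]
where the last term covers $F<d^2$. By Lemmas \ref{lem:res} and \ref{lem:nonres}, these chords contribute
\[
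\lesssim d+d^{-7\gamma}\fb+\lambda^4d^{3/2}\lesssim d,
\]
since $\fb\lesssim d^{4/3}$ and $7\gamma<1/3$.

On a chord with $\int\nu\one_\Gamma>1$, the integral of $\psi Q$ over the whole chord is the increment of $h$, which is at most $K$. By \eqref{psiQ} and Lemma \ref{lem:bad}(b),
\[
\int\one_\cB\,\psi Q\dd t\le K+\int\one_{\cB^c}|\psi Q|\dd t\lesssim1+\int\big(\cD+\Theta\jp vD(z)\big)\dd t .
\]
These chords have measure $\lesssim d$ by Lemma \ref{lem:res}. So they also contribute $\lesssim d$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The numbers $2^{-k}+d_{[k-20,k+21]}$ are summable by \eqref{bounds}, and $H_\Theta$ is bounded. By Proposition \ref{prop:mono}, the sequence $H_\Theta(k)$ converges for every $\Theta\in\cM$ with $\Theta\ge\Theta_0$.

By \eqref{macro2}, there are $M_k\in\cM_0$ with
\[
\sup_{k\le t\le k+1}\|F(t)-M_k\|_{L^1}\to0 .
\]
Let $M$ be a limit point of $(M_k)$. Since $\beta$ is bounded and uniformly continuous, and $M\le\Theta$,
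\[
\lim_kH_\Theta(k)=\iint(M\log M-M)-\iint M\log\Theta .
\]
If $M'$ is another limit point, then $\iint(M-M')\log\Theta$ does not depend on $\Theta$. The admissible functions $\log\Theta$ contain an open subset of $\cS_0$. Hence $\iint(M-M')p=0$ for every $p\in\cS_0$. The choice $p=\log M-\log M'$ gives $M=M'$. As $\cM_0$ is compact, $M_k$ converges to some $M_\infty\in\cM_0$, and the theorem follows.
\end{proof}

\end{document}
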